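# Superpolynomial Space Savings for Multi-Pass Reachability and Shortest Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a streaming algorithm for directed reachability and exact single-source shortest paths that, for every 2 ≤ p ≤ n, makes p·polylog(n) passes and uses

$$n^2\big/2^{\Omega(\sqrt{\log n\,\log p})}$$

bits of space. In particular, polylogarithmically many passes suffice for space $n^2/2^{\Omega(\sqrt{\log n})}$, and $n^{O(\delta^2)}$ passes suffice for space $n^{2-\delta}$. To our knowledge, every earlier algorithm saved at most a factor polynomial in its number of passes. The result rules out lower bounds of the form $n^2/\mathrm{poly}(p)$ for these problems. It also shows that the $2^{\Theta(\sqrt{\log n})}$ loss in the two-pass lower bound of Assadi and Raz is unavoidable once polylogarithmically many passes are allowed.

Along the way, we show that distances over paths of at most D edges, for constant D, can be computed in truly subquadratic space with O(log D) passes. Breadth-first search takes Θ(D) passes.

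## 1 Introduction

Directed reachability has been studied in the streaming model since the model's beginnings [HRR98]. The edges of an n-vertex graph arrive in an arbitrary order, the algorithm may read the stream several times, and we ask how much memory the extra passes save over the trivial O(n²) bits.

With few passes they save very little. One pass requires Ω(n²) bits [HRR98, FKMSZ08]. Assadi and Raz [AR20] proved that two passes require $n^2/2^{O(\sqrt{\log n})}$ bits, for both reachability and shortest paths. Chen et al. [CKPSSY21] extended an $n^{2-o(1)}$ bound to $o(\sqrt{\log n})$ passes. The subpolynomial losses in these bounds come from the use of Ruzsa–Szemerédi graphs, and one might take them for an artifact of the method.

The known algorithms are consistent with that view. Elkin [Elk17] computes exact shortest paths in Õ(p) passes and Õ(n²/p) space. In Õ(n) space, reachability was solved in $n^{1/2+o(1)}$ passes [JLS19, AJJST22]. Recently, Hoppenworth, Li, Mahabadi and Tarnawski [HLMT26] solved both problems in Õ(n) space and $n^{1/3+o(1)}$ passes. In each case p passes save a factor $p^{O(1)}$.

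For some closely related problems, no better saving is possible. For example, minimum s-t cut with large weights needs $\Omega(n^2/p^5)$ space [ACK19]. Is $n^2/p^{\Theta(1)}$ also the right tradeoff for reachability and shortest paths?

### 1.1 Our Contributions

We show that it is not. All algorithms below are randomized, succeed with high probability, and run in polynomial time. Edge weights are nonnegative, polynomially bounded integers. Undirected graphs are a special case.

**Reachability and shortest paths.** Our main result is the following tradeoff.

> **Result 1** (formalized in Theorems 2 and 3). For every 2 ≤ p ≤ n, single-source reachability can be solved in O(p log² n) passes, and exact single-source distances can be computed in O(p log⁴ n) passes, using $n^2/2^{\Omega(\sqrt{\log n\log p})}$ bits of space.

With p = 2, the space bound has the same form as the lower bound of [AR20]. With ω(log² n) passes, reachability falls below that bound, whatever the constant in its exponent. At the other end, space $n^{2-\delta}$ needs only $n^{O(\delta^2)}$ passes, where the earlier tradeoffs give $n^{\Theta(\delta)}$. Consequently, no p-pass lower bound of the form $n^2/\mathrm{poly}(p,\log n)$, or even $n^{2-o(1)}/p^{O(1)}$, holds for all p.

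**Paths with few edges.** The hard instances in [GO13, AR20, CKPSSY21] are layered graphs of small depth. For such graphs we obtain polynomial savings with very few passes.

> **Result 2** (formalized in Theorem 1 and Corollary 4.1). The least weight of a path with at most D edges, from a source to every vertex, can be computed
>
> - in $O(r D^{1/r}\log n)$ passes and $\tilde O(D^2 n^{2-1/r})$ space, for every integer r ≥ 1;
> - in O(log D) passes and $\tilde O(D^2 n^{2-1/(2D)})$ space.

The case r = 1 corresponds to Bellman–Ford. For a single pair of vertices, searching from both ends takes about D/2 passes, and Guruswami and Onak [GO13] showed that for constant D any improvement requires $n^{1+\Omega(1/D)}$ space. We are not aware of an earlier algorithm for constant D with o(D) passes and truly subquadratic space. Result 2 also shows that if an $n^{2-o(1)}$ lower bound against p passes uses graphs of constant depth, then that depth must be exponential in p.

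### 1.2 Our Techniques

The main new tool is an *interpolation lemma* (Section 3). Suppose we are told the distances from the source to k random vertices. Then we can recover the distances to all vertices in roughly n²/k space, with a number of passes that does not depend on the lengths of the paths.

Each vertex stores a short list of its most promising continuations, ranked using the sampled distances. A few vertices have lists that are too short, and we cannot tell which ones. We can, however, compute for every vertex a threshold such that its list is too short exactly when its distance is below the threshold. These thresholds define the ranking for the next round, and the exceptional set shrinks geometrically.

The distance from any source to a sampled vertex z is determined by one *backward* search from z. So after k backward searches of depth t, we can advance a forward search by t steps in a few passes, and we can do this repeatedly. With space n²/g there is room for about k/g forward searches at once. These deeper searches can then serve as the samples for still deeper searches in the opposite direction (Section 4). Each level divides the number of searches by about g and multiplies their depth by p. There is room for about log n / log g levels.

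Finally, searches of depth poly(g) suffice to handle paths of any length (Section 5). We therefore need $p^{\log n/\log g}\ge \mathrm{poly}(g)$, which gives $\log g=\Theta(\sqrt{\log n\log p})$.

Several ingredients are borrowed:

- Searching from random vertices goes back to [UY91].
- Lists of nearest neighbors are used in [SS99, Elk17, HLMT26].
- The sampling estimate in Claim 3.2 is the one used for bunches in [TZ05].
- Section 5 follows the use of ancestor sets and directed low-diameter clusters in [Fin18, JLS19, BNW22]. Its counting step resembles one in [CLRS20].
- Section 6.2 adapts the reduction from exact to approximate distances of [RHMGZ23], together with standard reweighting [KS97].

**Remark (what remains open).** We do not prove that Result 1 is tight, and it does not improve on [HLMT26] in Õ(n) space. We also do not obtain the same tradeoff for maximum bipartite matching, the third problem studied in [AR20].

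## 2 Preliminaries

**Notation.** The input is a directed graph G = (V, E, w) on n vertices, with at most one edge per ordered pair. We write d(u,v) for distances in G. Logarithms are base 2 and n is sufficiently large.

A *word* has O(log n) bits. Every number we store is infinite or is a rational with polynomially bounded numerator and denominator. "With high probability" means with probability at least $1-n^{-c}$, for any desired constant c.

A *potential* is a function φ from the vertices to [0,∞]. Its *closure* is

$$\phi^\star(v)=\min_u\ \big(\phi(u)+d(u,v)\big).$$

**Free arcs and hops.** Let H be a set of arcs with nonnegative weights, held in memory. The *hops* of a walk in E ∪ H are its edges from E; arcs of H are free. Let $d_H^t(u,v)$ be the least weight of a walk from u to v with at most t hops. When H is fixed, write

$$\phi^t(v)=\min_u\ \big(\phi(u)+d_H^t(u,v)\big).$$

Splitting and concatenating walks gives $(\phi^t)^{t'}=\phi^{t+t'}$. Bellman–Ford computes $\phi^t$ in t passes and O(n) words, apart from H.

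We call H a *shortcut set* if each arc (u,v) of H has weight at least d(u,v). In that case $d_H^t\ge d$.

## 3 An Interpolation Lemma for Distances

**Lemma 3.1.** Let Γ be a directed graph on N vertices with nonnegative weights, given as a stream. Let φ be a potential, and let π = φ* be its closure in Γ. Fix integers R ≥ 2 and 1 ≤ k ≤ N, and let γ ∈ (0,1/2). Let $Z_1,\dots,Z_R$ be independent lists, each consisting of k independent uniformly random vertices.

Given φ and the values of π on these lists, one can compute π with probability at least 1 − γ, using 3R passes and

$$O\!\left(\frac{R\,N^2\log(RN/\gamma)}{k^{1-1/R}}\right)\ \text{words.}$$

Let U be a known number exceeding all finite values of φ and π. Replacing each infinite value of φ by U replaces π by min(π,U). We may therefore assume that both functions are at most U. Set

$$F=\left\lceil \frac Nk\ln\frac{RN}{\gamma}\right\rceil,\qquad \ell=\left\lceil N^{1/R}F^{1-1/R}\right\rceil .$$

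### 3.1 The Algorithm

The algorithm stores sets of weighted arcs $\emptyset=T_0\subseteq T_1\subseteq\dots\subseteq T_R$. For 1 ≤ i ≤ R+1, define

$$c_i(u,x)=\min_{(u,v)\in E(\Gamma)}\ \big(w(u,v)+d_{T_{i-1}}(v,x)\big),$$

where $d_{T}$ is the distance using arcs of T only. So $c_i(u,x)$ is the least weight of one streamed edge followed by a stored walk, which may be empty.

For any potential χ in memory, the function $x\mapsto\min_u(\chi(u)+c_i(u,x))$ can be computed in one pass: relax the streamed edges once, and then run Dijkstra's algorithm on $T_{i-1}$.

> **Algorithm Interpolate.** Set $\kappa_0\equiv U+1$. For i = 1, …, R:
>
> 1. In one pass, compute $\beta_i(x)=\min_{z\in Z_i}(\pi(z)+c_i(z,x))$ for all x.
> 2. Define $\mathrm{score}_i(u,x)=\min\{\beta_i(x),\kappa_{i-1}(x)\}-c_i(u,x)$. In one pass, find for each u the ℓ+1 vertices x of highest finite score, or all vertices of finite score if there are fewer.
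> 3. Form $T_i$ by adding to $T_{i-1}$, for each u, the arcs (u,x) to the first ℓ of these vertices, with weights $c_i(u,x)$.
> 4. Let $\theta_i(u)$ be the (ℓ+1)-st highest score of u, or −∞ if there is none. Set $\kappa_i=\min\{\kappa_{i-1},\theta_i\}$.
>
> Then set $\psi_0=\min\{\phi,\beta_1,\dots,\beta_R\}$. In R further passes, compute
> $$\psi_{j+1}(x)=\min\Big\{\psi_j(x),\ \min_u\big(\psi_j(u)+c_{R+1}(u,x)\big)\Big\},$$
> and output $\psi_R$.

To implement Step 2, when an edge (u,v) arrives we compute $d_{T_{i-1}}(v,\cdot)$ in memory. This gives u an offer for the score of each x. We keep the best offers for ℓ+1 distinct vertices, breaking ties by name. If x belongs in the final list, then its best offer is accepted on arrival and never evicted, so the list is correct.

The algorithm makes 3R passes and stores O(RNℓ) words, which is within the claimed bound.

### 3.2 Proof of Lemma 3.1

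By induction on i, every stored weight and every finite $c_i(u,x)$ is the weight of a walk in Γ. Hence

$$\pi(x)\le\pi(u)+c_i(u,x). \tag{1}$$

In particular, all $\beta_i$ and all $\psi_j$ are at least π.

For the analysis, define

$$A_i=\{u:\pi(u)<\kappa_i(u)\}.$$

These sets decrease with i, and $A_0$ contains all vertices. Put $A_{-1}=A_0$. Say that u *beats* x in round i if $\mathrm{score}_i(u,x)>\pi(u)$, that is, if

$$\pi(u)+c_i(u,x)<\min\{\beta_i(x),\kappa_{i-1}(x)\}.$$

Two facts follow directly.

- **(a)** If u beats x in round i, then $x\in A_{i-1}$, by (1).
- **(b)** A vertex $u\in A_{i-1}$ lies in $A_i$ exactly when it beats more than ℓ vertices in round i. Otherwise, $T_i$ contains the arc from u to every vertex that u beats in round i.

**Claim 3.2.** With probability at least 1 − γ, the set $A_R$ is empty.

*Proof.* Fix i and x, and condition on $Z_1,\dots,Z_{i-1}$. This fixes $c_i$. Sort the vertices u in increasing order of $\pi(u)+c_i(u,x)$. If $Z_i$ contains one of the first F vertices, then only vertices among the first F can beat x. So more than F vertices beat x with probability at most $e^{-Fk/N}\le\gamma/(RN)$. By a union bound, with probability at least 1 − γ this happens for no i and no x.

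In that case, counting beating pairs with (a) and (b) gives $\ell|A_i|\le F|A_{i-1}|$. Thus

$$|A_{R-1}|\le N(F/\ell)^{R-1}\le\ell .$$

By (a), no vertex beats more than ℓ vertices in round R. By (b), $A_R$ is empty. ∎

Now fix a vertex v. Take a path to v that attains π(v). It starts at a vertex where φ = π, and along each of its edges π increases by exactly the weight of the edge. Let $v_0,v_1,\dots,v_q=v$ be the part of this path that starts at its last vertex with $\psi_0=\pi$. Then

$$\beta_i(v_j)>\pi(v_j)\qquad\text{for all } i \text{ and all } j\ge1. \tag{2}$$

**Claim 3.3.** Let 0 ≤ i ≤ R and 0 ≤ a < b ≤ q. Suppose that $v_b\in A_{i-1}$ and that none of $v_{a+1},\dots,v_{b-1}$ lies in $A_i$. Then

$$c_{i+1}(v_a,v_b)=\pi(v_b)-\pi(v_a).$$

*Proof.* The inequality "≥" is (1). We prove "≤" by induction on i. If i = 0, then b = a+1 and the edge $(v_a,v_b)$ suffices.

Let i ≥ 1. Put $a_0=a$, and let $a_1<\dots<a_m=b$ be the indices in (a,b] whose vertices lie in $A_{i-1}$. The induction hypothesis applies to each consecutive pair and gives

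$$c_i(v_{a_j},v_{a_{j+1}})=\pi(v_{a_{j+1}})-\pi(v_{a_j})\qquad(0\le j<m).$$

Take 1 ≤ j < m, and write $u=v_{a_j}$ and $x=v_{a_{j+1}}$. Then $\pi(u)+c_i(u,x)=\pi(x)$. This is less than $\beta_i(x)$ by (2), and less than $\kappa_{i-1}(x)$ because $x\in A_{i-1}$. So u beats x in round i. Since $u\in A_{i-1}\setminus A_i$, fact (b) shows that $T_i$ contains the arc (u,x) with weight π(x) − π(u).

The first piece, from $v_a$ to $v_{a_1}$, is realized by one streamed edge followed by a walk in $T_{i-1}$. All later pieces are arcs of $T_i$. Their concatenation is one streamed edge followed by a walk in $T_i$, and its weight is $\pi(v_b)-\pi(v_a)$. ∎

To finish, assume that $A_R$ is empty. Let $q_i$ be the largest j ≥ 1 with $v_j\in A_i$, or 0 if there is none. Then

$$0=q_R\le q_{R-1}\le\dots\le q_0=q.$$

Whenever $q_i<q_{i-1}$, Claim 3.3 applies with $a=q_i$ and $b=q_{i-1}$. Since $c_{R+1}\le c_{i+1}$, induction on j shows that $\psi_j$ equals π at $v_{q_{R-j}}$. Hence $\psi_R(v)=\pi(v)$. This proves Lemma 3.1. ∎

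## 4 The Bounded-Hop Distance Problem

A *query* is a pair (φ,t), and its answer is the function $\phi^t$.

**Theorem 1.** Let D, r ≥ 1 and R ≥ 2 be polynomially bounded integers, and let σ = 1 − 1/R. Let δ > 0 be such that

$$\alpha:=\sigma^{r-1}-\delta\,(1+\sigma+\dots+\sigma^{r-1})\ \ge 0 .$$

For any set H of free arcs, any $\lceil n^\alpha\rceil$ queries with t ≤ D can be answered with high probability in $3rR\lceil D^{1/r}\rceil$ passes, using $O(R^2D^2n^{2-\delta}\log n)$ words apart from H.

*Proof.* Let $\Lambda=\lceil D^{1/r}\rceil$ and $D_j=\min\{D,\Lambda^j\}$. Define

$$a_1=1-\delta,\qquad a_{j+1}=\sigma a_j-\delta,\qquad k_j=\lceil n^{a_j}\rceil .$$

Then $1>a_1\ge\dots\ge a_r=\alpha\ge0$. For j = 1, …, r we construct a *level-j algorithm* that answers $Rk_j$ queries with $t\le D_j$. It works equally in the given graph and in its reverse, where the arcs of H are reversed as well. Level r proves the theorem.

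Level 1 runs Bellman–Ford on all its queries in parallel. It takes at most Λ passes and $O(Rn^{2-\delta})$ words.

For level j+1, let Γ be the graph on $V\times\{0,\dots,D_j\}$ with the following edges, which inherit their weights:

- an edge from (u,i) to (v,i+1), for each (u,v) ∈ E and each $i<D_j$;
- an edge from (u,i) to (v,i), for each (u,v) ∈ H and each i.

The graph Γ has N ≤ 2nD vertices, and one pass over E yields one pass over Γ. Extend a potential φ on V to Γ by giving every (v,i) the value φ(v). The closure of this extension is

$$\pi(v,i)=\phi^i(v)=\min_u\big(\phi(u)+d_H^i(u,v)\big). \tag{3}$$

> **Level j+1.**
>
> 1. Draw R lists of $k_j$ uniformly random vertices of Γ.
> 2. Call level j once on the reverse graph to obtain $d_H^i(\cdot,z)$ for every sampled (z,i). The query for (z,i) has hop bound i, and its potential is 0 at z and ∞ elsewhere.
> 3. Process all queries in parallel. For a query (φ,t), use (3) to evaluate π on the samples, and run Interpolate on Γ. With $i=\min\{t,D_j\}$, replace the query by $(\phi^i,t-i)$. Repeat until the remaining hop bound is zero.

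Step 3 has at most Λ repetitions, because $D_{j+1}\le\Lambda D_j$. All repetitions use the same samples and the same output of Step 2. So each level adds at most 3RΛ passes.

The output of Step 2 occupies $Rk_jn=O(Rn^{2-\delta})$ words. We take γ to be inverse polynomial in n. By Lemma 3.1 and the definition of $a_{j+1}$, Step 3 uses

$$Rk_{j+1}\cdot O\!\left(\frac{R\,n^2D^2\log n}{k_j^{\sigma}}\right)=O\big(R^2D^2n^{2-\delta}\log n\big)\ \text{words.}$$

It remains to justify reusing the samples. Consider the ideal execution in which every call to Interpolate returns the correct answer. The potentials passed to Interpolate at a given level are then of the form φ or $\phi^{t'}$, where φ comes from a query to that level. They are determined by the graph and those queries, so they are independent of that level's samples. Lemma 3.1 therefore applies to each call of the ideal execution. There are polynomially many calls, so with high probability all of them succeed. In that event the real execution coincides with the ideal one. ∎

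**Corollary 4.1** (formalization of Result 2). For 2 ≤ D ≤ n, the least weights of paths with at most D edges from a source to all vertices can be computed with high probability

1. in $O(rD^{1/r}\log n)$ passes and $\tilde O(D^2n^{2-1/r})$ space, for any integer r ≥ 1;
2. in $12\lceil\log D\rceil$ passes and $\tilde O(D^2n^{2-1/(2D)})$ space.

*Proof.* Apply Theorem 1 with H empty.

For part 1, let R = ⌈log n⌉. If r ≥ R, there is room to store the graph. Otherwise take δ = 1/r − 1/R. Then α ≥ 1 − r/R − rδ = 0.

For part 2, take R = 2, r = ⌈log D⌉ and $\delta=1/(2^r-1)\ge1/(2D)$. Then α = 0. ∎

## 5 Reducing the Number of Hops

We now use searches with O(g) hops to store Õ(n²/g) arcs, after which every path can be approximated by a walk with poly(g) hops.

**Lemma 5.1.** Let 1 ≤ g ≤ n be an integer, and let Δ > 0 and ε ∈ (0,1]. For a large constant C, set

$$\zeta=\lceil Cg^2\ln n\rceil,\qquad h=384g,\qquad D=\lceil 8h\zeta/\varepsilon\rceil .$$

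With high probability, one can compute a shortcut set H such that

$$d_H^D(u,v)\le d(u,v)+\varepsilon\Delta\qquad\text{whenever } d(u,v)\le\Delta .$$

The computation makes O(log n) calls to the algorithm of Theorem 1, each with ζ queries of hop bound h. Apart from these calls, it uses O(log n) passes and $O((n^2/g)\log n+n\zeta)$ words.

### 5.1 The Halving Step

Start with H empty and with M the least power of two that is at least n. While M > D, we perform the step below and then halve M.

Put η = Δ/M, ρ = hη, τ = 1/(16g) and m = ⌈n/g⌉. Give each edge e ∈ E the *length* len(e) = w(e) + η, and give each arc of H a length equal to its weight. Let λ(u,v) be the distance in E ∪ H under these lengths, where H is the set at the start of the step. Note that λ ≥ d.

A walk of length less than ρ has fewer than h hops. So one query of hop bound h, with lengths in place of weights, determines min{λ(z,·),ρ}. The same query in the reverse graph determines min{λ(·,z),ρ}.

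Define

$$K(x,v)=\max\{0,\ 1-\lambda(x,v)/\rho\}.$$

Call an edge of E *short* if its length is at most τρ.

> **Halving step.**
>
> 1. Draw a list Z of ζ uniformly random vertices. Compute min{λ(z,·),ρ} and min{λ(·,z),ρ} for each z ∈ Z.
> 2. Call v *clustered* if some z ∈ Z has λ(z,v) < ρ and λ(v,z) < ρ. Choose one such z as the *center* of v, and add the arcs (v,z) and (z,v) to H with weight ρ.
> 3. Let $f(v)=\frac1\zeta\sum_{z\in Z}K(z,v)$. In one pass, for each v, consider the short edges (u,v) with u unclustered. Add to H the m of them with largest f(u), or all of them if there are fewer. They keep their weights w.

The step adds at most n(m+2) arcs, and H remains a shortcut set.

Let e = (u,v) be an edge of E or an arc of the old set H. The triangle inequality gives, for every x,

$$K(x,v)\ge K(x,u)-\frac{\mathrm{len}(e)}{\rho},\qquad\text{and hence}\qquad f(v)\ge f(u)-\frac{\mathrm{len}(e)}{\rho}. \tag{4}$$

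Let $\bar f(v)=\frac1n\sum_{x\in V}K(x,v)$. By Hoeffding's inequality and union bounds, the following two events hold with high probability, and we assume them.

- **(E1)** $|f(v)-\bar f(v)|\le\tau$ for every v.
- **(E2)** For every y, if at least n/(2g) vertices x satisfy both λ(x,y) < ρ and λ(y,x) < ρ, then Z contains one of them.

By (4), f can decrease only slowly along a walk. The next claim says that it increases across each edge that Step 3 rejects.

**Claim 5.2.** Suppose (u,v) is short, u is unclustered, and Step 3 does not add (u,v). Then f(v) ≥ f(u) + τ.

*Proof.* Suppose that f(v) < f(u) + τ. Let Y be the set of tails of the edges into v that Step 3 adds. Then Y consists of exactly m unclustered vertices.

Fix y ∈ Y. We have f(y) ≥ f(u) > f(v) − τ, so (E1) gives $\bar f(v)-\bar f(y)<3\tau$. Therefore

$$\sum_{x\in V}\big(K(x,v)-K(x,y)+\tau\big)<4\tau n\le m/4 .$$

Every term is nonnegative by (4), since (y,v) is short. If x ∈ Y and λ(x,y) ≥ ρ, then K(x,y) = 0. Also K(x,v) ≥ 1 − τ, since (x,v) is short. So the term for such an x is at least 1, and there are fewer than m/4 such x.

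Summing over y, fewer than m²/4 ordered pairs (x,y) ∈ Y² have λ(x,y) ≥ ρ. So fewer than m²/2 ordered pairs are at distance at least ρ in one direction or the other. Hence some y ∈ Y has more than m/2 ≥ n/(2g) vertices at distance less than ρ in both directions. By (E2), y is clustered, a contradiction. ∎

**Claim 5.3.** Let P be a walk with at most M hops and weight at most 2Δ before the step. After the step, there is a walk with the same endpoints, at most M/2 hops, and weight at most w(P) + 2ζρ.

*Proof.* We have len(P) ≤ 2Δ + Mη = 3Δ.

Follow P. On reaching a clustered vertex u with center z, let u′ be the last vertex on P whose center is z. Replace the portion from u to u′ by the free arcs u → z → u′. Then take the next arc of P, if there is one, and continue.

Each center is used at most once, so the weight grows by at most 2ζρ. Apart from the inserted free arcs, the new walk consists of at most ζ arcs leaving clustered vertices and at most ζ+1 disjoint stretches of P in which every arc has an unclustered tail. In these stretches, use the free copy of each edge that Step 3 added.

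Consider one stretch Q. It has at most len(Q)/(τρ) edges of E that are not short. Suppose it has s short edges that were not added. Since 0 ≤ f ≤ 1, Claim 5.2 and (4) give sτ − len(Q)/ρ ≤ 1.

Summing over the stretches, the number of hops is at most

$$\zeta+\frac{\zeta+1}{\tau}+\frac{2\cdot 3\Delta}{\tau\rho}\ \le\ 33g\zeta+\frac{96gM}{h}\ \le\ \frac M4+\frac M4 .$$

The last inequality uses h = 384g and M > D ≥ 8hζ. ∎

### 5.2 Concluding the Proof of Lemma 5.1

Let d(u,v) ≤ Δ. Initially, a shortest path from u to v has at most M hops. Apply Claim 5.3 at every step.

The step with parameter M adds at most 2ζhΔ/M to the weight. The values of M are distinct powers of two larger than D, so the total increase is at most 4ζhΔ/D ≤ εΔ/2. In particular, the weight stays at most 2Δ, as Claim 5.3 requires. The final walk has at most D hops.

There are O(log n) steps, and each uses two calls to Theorem 1 and one further pass. This gives the stated resource bounds. ∎

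## 6 Graph Streaming Algorithms

Fix 2 ≤ p ≤ n, and set

$$r=\left\lceil\sqrt{\frac{\log n}{\log p}}\right\rceil,\qquad R=2r,\qquad \delta=\frac1{4r},\qquad g=\left\lceil n^{1/(28r)}\right\rceil .$$

We will use Lemma 5.1 with 1/ε = O(log n), so that D = O(g³ log² n).

**Proposition 6.1.** With these parameters, ζ queries of hop bound at most D can be answered in O(p log n) passes. The shortcut set of Lemma 5.1 can be built in O(p log² n) passes. Both computations use $n^2/2^{\Omega(\sqrt{\log n\log p})}$ bits.

*Proof.* In Theorem 1 we have $\sigma^{r-1}\ge1/2$, so α ≥ 1/2 − rδ = 1/4. The number of queries is $\zeta=O(n^{1/14}\log n)\le n^{1/4}$, so the theorem applies.

For the passes, the choice of r gives $n^{1/r^2}\le p$. It also gives

$$\frac{2\log\log n}{r}\le 2\log\log n\sqrt{\frac{\log p}{\log n}}\le\frac{\log p}{2}.$$

Hence

$$D^{1/r}=O\big(n^{3/(28r^2)}(\log n)^{2/r}\big)=O(p).$$

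A call to Theorem 1 therefore takes O(r²p) = O(p log n) passes, and Lemma 5.1 makes O(log n) calls.

The space is

$$\tilde O\big(g^6n^{2-1/(4r)}+n^2/g+n\zeta\big)=\tilde O\big(n^{2-1/(28r)}\big).$$

Since $r\le2\sqrt{\log n/\log p}$, we have $n^{1/(28r)}\ge2^{\sqrt{\log n\log p}/56}$. This factor absorbs the polylogarithmic terms. ∎

### 6.1 Directed Reachability

**Theorem 2** (formalization of Result 1, reachability). For every 2 ≤ p ≤ n, the set of vertices reachable from a given source s can be computed with high probability in O(p log² n) passes and $n^2/2^{\Omega(\sqrt{\log n\log p})}$ bits of space.

*Proof.* Give every edge weight zero and apply Lemma 5.1 with Δ = ε = 1. If s reaches v, then d(s,v) = 0, so $d_H^D(s,v)$ is finite. If s does not reach v, then $d_H^D(s,v)$ is infinite, because H is a shortcut set. One more query computes $d_H^D(s,\cdot)$. Proposition 6.1 bounds the resources. ∎

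The same space bound follows for two related tasks.

- **Strong components, topological order and acyclicity.** Schudy [Sch08] reduces these problems to O(log² n) rounds of multi-source reachability in vertex-disjoint induced subgraphs; see [HLMT26, GJ26] for streaming versions. The subgraphs are described by O(n) words, so p·polylog(n) passes suffice.
- **Testing whether a given bipartite matching is maximum.** This is one reachability computation in the residual graph. It covers the matching instances that [AR20] obtains by reduction from reachability.

### 6.2 Single-Source Shortest Paths

**Theorem 3** (formalization of Result 1, shortest paths). For every 2 ≤ p ≤ n, the exact distances from a given source s can be computed with high probability in O(p log⁴ n) passes and $n^2/2^{\Omega(\sqrt{\log n\log p})}$ bits of space.

Lemma 5.1 preserves distances only approximately. We remove the error with the smoothing method of [RHMGZ23], and include a proof of the version we need.

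**Lemma 6.2.** Suppose d(s,v) ≤ U for all v, where U is a polynomially bounded power of two. In O(p log³ n) passes and the space of Proposition 6.1, one can compute with high probability an integer function ψ such that

1. ψ(s) = 0;
2. ψ(v) ≤ ψ(u) + w(u,v) for every edge (u,v);
3. ψ(v) ≥ ⌊d(s,v)/2⌋ for every v.

*Proof.* Let L = ⌈log(nU)⌉, $\mu_i=1+i/L$ and $\xi_i=U/2^i$. For i = 0, …, L we construct $\phi_i$ with $\phi_i(s)=0$, $\phi_i\ge d(s,\cdot)$, and

$$\phi_i(v)\le\phi_i(u)+\mu_i\,d(u,v)+\xi_i\qquad\text{for all }u,v. \tag{5}$$

Let $\phi_0$ be 0 at s and U elsewhere. Given $\phi_i$, build H by Lemma 5.1 with $\Delta=L\xi_i$ and ε = 1/(4L). Then use one query, with all weights multiplied by $\mu_{i+1}$, to compute

$$\phi_{i+1}(v)=\min_u\big(\phi_i(u)+\mu_{i+1}\,d_H^D(u,v)\big).$$

Compare this with the ideal value

$$\chi(v)=\min_u\big(\phi_i(u)+\mu_{i+1}\,d(u,v)\big).$$

If u attains χ(v), then $\chi(v)\le\phi_i(v)$ and (5) give $(\mu_{i+1}-\mu_i)\,d(u,v)\le\xi_i$. Thus d(u,v) ≤ Δ, and Lemma 5.1 yields

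$$\chi\le\phi_{i+1}\le\chi+2\varepsilon\Delta=\chi+\xi_{i+1}.$$

Since $\chi(v)\le\chi(u)+\mu_{i+1}d(u,v)$ for all u and v, inequality (5) holds for i+1. Also $\phi_{i+1}\ge\chi\ge d(s,\cdot)$ and $\phi_{i+1}(s)\le\phi_i(s)=0$.

At the end, $\mu_L=2$ and $\xi_L\le1/n$. Choose θ among the 2n multiples of 1/(2n) in [0,1) so that every number $x_v=\phi_L(v)/2+\theta$ has fractional part at least 1/(2n). This is possible because each vertex excludes only one choice. Set $\psi(v)=\lfloor x_v\rfloor$.

Properties 1 and 3 are immediate. For an edge (u,v), inequality (5) gives $x_v-1/(2n)\le x_u+w(u,v)$. Therefore

$$\psi(v)=\lfloor x_v-1/(2n)\rfloor\le\psi(u)+w(u,v),$$

which is property 2. There are L = O(log n) iterations, each of O(p log² n) passes. ∎

*Proof of Theorem 3.* Let W be a bound on the weights. Add a new source with an edge of weight 0 to s and edges of weight nW+1 to all other vertices, and call it s from now on. These edges are generated from memory. All distances from the source are now finite, and a distance exceeds nW exactly when the vertex was unreachable. Next, double all weights, so that all distances are even. Let U be a polynomially bounded power of two that bounds them.

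Apply Lemma 6.2 and replace each weight w(u,v) by w(u,v) + ψ(u) − ψ(v). The new weights are nonnegative, polynomially bounded integers. The new distance to v is

$$d(s,v)-\psi(v)\le\lceil d(s,v)/2\rceil .$$

After log U repetitions, all distances are at most 1. Between repetitions we keep only the sum Ψ of the functions ψ, which is enough to reweight each edge as it arrives.

At the end, the distance to v before reweighting is either Ψ(v) or Ψ(v)+1. It is the even one of these two numbers. The O(log n) repetitions take O(p log⁴ n) passes in total. ∎

Finally, fix δ ∈ (0,1) and take $p=n^{C\delta^2}$ for a large absolute constant C. If p ≤ n, Theorems 2 and 3 give space $O(n^{2-\delta})$ with $n^{O(\delta^2)}$ passes. If p > n, Bellman–Ford already achieves these bounds.

## References

- [ACK19] S. Assadi, Y. Chen, S. Khanna. Polynomial pass lower bounds for graph streaming algorithms. STOC 2019.
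- [AJJST22] S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.
- [AR20] S. Assadi, R. Raz. Near-quadratic lower bounds for two-pass graph streaming algorithms. FOCS 2020.
- [BNW22] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- [CKPSSY21] L. Chen, G. Kol, D. Paramonov, R. Saxena, Z. Song, H. Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. STOC 2021.
- [CLRS20] S. Chechik, Y. P. Liu, O. Rotem, A. Sidford. Constant girth approximation for directed graphs in subquadratic time. STOC 2020.
- [Elk17] M. Elkin. Distributed exact shortest paths in sublinear time. STOC 2017.
- [Fin18] J. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. STOC 2018.
- [FKMSZ08] J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, J. Zhang. Graph distances in the data-stream model. SIAM J. Comput., 2008.
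- [GJ26] P. Ghosh, A. Janfaza. Square-root pass semi-streaming algorithms for digraph problems. arXiv:2611.03594, 2026.
- [GO13] V. Guruswami, K. Onak. Superlinear lower bounds for multipass graph processing. CCC 2013.
- [HLMT26] G. Hoppenworth, G. Z. Li, S. Mahabadi, J. Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.
- [HRR98] M. Henzinger, P. Raghavan, S. Rajagopalan. Computing on data streams. External Memory Algorithms, 1998.
- [JLS19] A. Jambulapati, Y. P. Liu, A. Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.
- [KS97] P. Klein, S. Subramanian. A randomized parallel algorithm for single-source shortest paths. J. Algorithms, 1997.
- [RHMGZ23] V. Rozhoň, B. Haeupler, A. Martinsson, C. Grunau, G. Zuzic. Parallel breadth-first search and exact shortest paths and stronger notions for approximate distances. STOC 2023.
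- [Sch08] W. Schudy. Finding strongly connected components in parallel using O(log² n) reachability queries. SPAA 2008.
- [SS99] H. Shi, T. Spencer. Time-work tradeoffs of the single-source shortest paths problem. J. Algorithms, 1999.
- [TZ05] M. Thorup, U. Zwick. Approximate distance oracles. J. ACM, 2005.
- [UY91] J. Ullman, M. Yannakakis. High-probability parallel transitive-closure algorithms. SIAM J. Comput., 1991.
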